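\documentclass[11pt]{amsart}
\usepackage[text={450pt,610pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}\newcommand{\KK}{\mathbb K}
\newcommand{\Af}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
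\newcommand{\cC}{\mathcal C}\newcommand{\cN}{\mathcal N}\newcommand{\cI}{\mathcal I}
\newcommand{\fY}{\mathfrak Y}\newcommand{\fZ}{\mathfrak Z}\newcommand{\fm}{\mathfrak m}
\newcommand{\Mi}{\overline{\mathcal M}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\conv}{conv}\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Def}{Def}\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Deformations and smoothings of isolated toric singularities]
{Versal deformations and smoothings\\ of isolated toric singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the miniversal deformation of an arbitrary isolated toric singularity of dimension three, in all multidegrees at once. Its base is the product of an affine space and the Minkowski schemes of certain lattice polygons, which lie in the roof of the defining cone. We also decide, in every dimension, which isolated toric singularities are smoothable, and we list the smoothing components. No $\QQ$-Gorenstein assumption is made.
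\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%=====================================================================
\section{Introduction}

An affine toric variety is given by a polyhedral cone, so its deformations should be visible in that cone as well. This paper is about making them visible when the singularity is isolated. We work over $\CC$.

\subsection{Deformations in a single degree}
Let $N$ and $M$ be dual lattices of rank $n$, and let $\sigma\subset N_\RR$ be a cone such that $X=\Spec\CC[\sigma^\vee\cap M]$ has an isolated singularity. The space $T^1_X$ of first order deformations is finite dimensional and $M$-graded, and it contains the base of the miniversal deformation as a germ.

For $n=2$ the components of this germ are known, and each of them smooths $X$ \cite{KSB,Chr,Ste}. For $n\ge3$ there is a complete answer in the $\QQ$-Gorenstein case. Such an $X$ is rigid unless $\sigma$ is the cone over a lattice polygon $F$ in height one \cite{Alt95}. In the remaining case Altmann \cite{Alt97} showed that the base is the \emph{Minkowski scheme} $\Mi(F)$, whose components correspond to the maximal decompositions of $F$ into lattice summands. In \cite[(1.2)]{Alt97} he also posed the general problem of finding the versal deformation of a toric singularity by combinatorial means.

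Without the $\QQ$-Gorenstein assumption, $T^1_X$ is spread over many degrees, and these have been studied one at a time. Homogeneous families are constructed in \cite{Alt00}. Altmann and Kastner \cite{AK} found the part of the versal deformation in one primitive degree $-R$ with $R\in\sigma^\vee$, and they asked whether such parts can be assembled. Further results about a single degree are in \cite{ACF2,Fil26}. Families involving several degrees are known for non-isolated Gorenstein singularities \cite{CFP,Fil25,FZ}. To our knowledge, neither the whole versal base nor a criterion for smoothability has been available for general isolated toric singularities in any dimension $n\ge3$.

\subsection{All degrees at once}
Let $a_1,\dots,a_m$ be the primitive generators of $\sigma$. The compact faces of the polyhedron $\conv(a_1,\dots,a_m)+\sigma$ form the \emph{roof} of $\sigma$. For $n=3$ this is an $m$-gon, cut along diagonals into smaller polygons. Our first main result, Theorem~\ref{th:versal}, says that the versal base of $X$ is the germ of
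\[
\Af^{\cP}\times\prod_F\Mi(F),
\]
where $F$ runs through the polygons of the roof in lattice height one and $\cP$ is an explicit finite set. We also write down the family. In particular, different degrees never obstruct each other, and all reduced components are smooth. Conversely, every product of Minkowski schemes of polygons occurs up to a smooth factor, cf.\ Corollary~\ref{cor:occur}.

The geometry behind the formula is that the roof defines the small canonical model $X^+\to X$, and that every deformation of $X$ lifts to $X^+$. For surfaces one needs a whole list of P-resolutions to capture the reduced components \cite{KSB}. For threefolds one model captures the entire base.

\subsection{Smoothability}
The second main result is the classification of the smoothable isolated toric singularities. Let $n\geq 3$.
\begin{enumerate}
\item For $n=3$, the singularity is smoothable if and only if every polygon of the roof lies in height one, has primitive edges, and is a Minkowski sum of primitive segments and unimodular triangles. The smoothing components correspond to the choices of such a decomposition for each polygon (Theorem~\ref{th:smooth3}).
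\item For $n\ge4$, it is smoothable if and only if $X^+$ is smooth and the exceptional locus of $X^+\to X$ is a union of curves, none of which has normal bundle $\cO(-1)^{\oplus(n-1)}$. Then the versal base is smooth (Theorem~\ref{th:smooth4}).
\end{enumerate}
The second condition can also be read off from the roof. It forces the roof to be a stacked unimodular triangulation.

\subsection{Regluing instead of equations}
We never use the equations of $X$. Instead we reglue the toric charts of $X\setminus\{0\}$. \v Cech methods of this kind were developed for toric varieties by Ilten and Robins \cite{IR}, and our gluing maps are the elementary automorphisms familiar from wall crossing \cite{GS}. The new point is that they can be arranged along the diagonals of the roof. As these do not cross, the closing condition around $\sigma$ splits into one condition for each polygon. This happens in Sections~\ref{sec:roof}--\ref{sec:versal}, which also reprove Altmann's theorem. Sections~\ref{sec:general}--\ref{sec:higher} deal with smoothings.

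%=====================================================================
\section{The roof of a cone}\label{sec:roof}

\subsection{The canonical model}
From now on $n\ge3$, and $\sigma\subset N_\RR$ is a pointed, full-dimensional rational cone all of whose proper faces are smooth. We denote by $0\in X$ the fixed point and put $U=X\setminus\{0\}$.

\begin{definition}
The \emph{roof} of $\sigma$ is the complex of compact faces of $\Pi=\conv(a_1,\dots,a_m)+\sigma$. For each facet $F$ of the roof, let $R_F\in M_\QQ$ be the linear form which equals $1$ on $F$. We call $F$ \emph{Gorenstein} if $R_F\in M$. A face of the roof is \emph{inner} if it meets the interior of $\sigma$.
\end{definition}

The word roof goes back to Reid \cite{Rei}. We have $R_F>1$ on $\Pi\setminus F$. The cones over the faces of the roof form a subdivision of $\sigma$ which has no new rays and leaves the proper faces of $\sigma$ unchanged. It defines a projective morphism $X^+\to X$ which is an isomorphism over $U$, and $K_{X^+}$ is an ample $\QQ$-Cartier divisor. The fiber $E$ over $0$ is the union of the orbits of the inner faces, so $\dim E\le n-2$. We write $X_F$ for the affine chart belonging to a face $F$.

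For $n=3$ we number the $a_i$ cyclically, with indices modulo $m$. The edges of the roof are the \emph{boundary edges} $e_i=[a_i,a_{i+1}]$ and some non-crossing \emph{diagonals}. The facets, joined along the diagonals, form a tree.

\begin{lemma}\label{lem:descend}
Let $R\in M\setminus\inte\sigma^\vee$ and $\pair{a_i}{R}=1$. Then the roof has an edge $[a_i,a_j]$ with $\pair{a_j}{R}\le0$.
\end{lemma}
\begin{proof}
A linear form cutting out an unbounded face of $\Pi$ lies on the boundary of $\sigma^\vee$, so its minimum on $\Pi$ is $0$. Hence that face is $\Pi\cap\tau$ for a face $\tau$ of $\sigma$, and its tail cone is $\tau$. It follows that the only unbounded edge of $\Pi$ at $a_i$ is $\RR_{\ge1}a_i$, along which $R$ increases. If $R$ did not decrease along any compact edge at $a_i$, then $R\ge1$ on all of $\Pi$, contradicting $R\notin\inte\sigma^\vee$.
\end{proof}

\subsection{Minkowski schemes}\label{ss:mink}
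Let $F$ be a lattice polygon with vertices $b_1,\dots,b_p$ in cyclic order and edge vectors $d_l=b_{l+1}-b_l$. The $d_l$ need not be primitive. Consider the vector valued polynomials
\[
q_k(t)=t_1^kd_1+\dots+t_p^kd_p\qquad(k\ge1).
\]

\begin{definition}[{\cite[\S2 and (3.6)]{Alt97}}]
The \emph{Minkowski scheme} $\Mi(F)\subset\Af^p$ is defined by $t_p=0$ and $q_k(t)=0$ for all $k\ge1$. An \emph{edge decomposition} of $F$ is a partition $\{1,\dots,p\}=I_0\sqcup\dots\sqcup I_r$ such that $\sum_{l\in I_\nu}d_l=0$ for every $\nu$. It is \emph{maximal} if it cannot be refined.
\end{definition}

Altmann divides by the line $\CC\cdot(1,\dots,1)$ instead of setting $t_p=0$, which gives the same scheme. An edge decomposition yields lattice polytopes
\[
F_\nu=\conv(b_1^\nu,\dots,b_p^\nu),\qquad b_l^\nu=\textstyle\sum_{j<l,\ j\in I_\nu}d_j,
\]
with $F=b_1+F_0+\dots+F_r$. If all $d_l$ are primitive, then every decomposition of $F$ into lattice summands arises in this way. By Vandermonde's determinant, a point $t$ solves all $q_k$ exactly if the level sets of $l\mapsto t_l$ form an edge decomposition. So the reduced components of $\Mi(F)$ are linear spaces, one of dimension $r$ for each maximal edge decomposition into $r+1$ summands. For a triangle, $\Mi(F)$ is a reduced point. We call a summand \emph{unimodular} if it is a primitive segment or a triangle of lattice area $\frac12$.

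\begin{example}\label{ex:main}
Our running example is the cone in $\ZZ^3$ with the ten generators
\[
a_1=(1,0,0),\quad a_6=(0,1,0),\quad (3,1,\pm1),\quad(4,3,\pm2),\quad(3,4,\pm2),\quad(1,3,\pm1).
\]
\begin{center}
\begin{tikzpicture}[scale=.8]
\draw[thick] (0,0)--(1.4,1.4)--(2.4,1.6)--(3.2,1.6)--(4.2,1.4)--(5.6,0)--(4.2,-1.4)--(3.2,-1.6)--(2.4,-1.6)--(1.4,-1.4)--cycle;
\draw (0,0)--(5.6,0);
\foreach \x/\y in {0/0,1.4/1.4,2.4/1.6,3.2/1.6,4.2/1.4,5.6/0,4.2/-1.4,3.2/-1.6,2.4/-1.6,1.4/-1.4}
  \fill (\x,\y) circle (2pt);
\node[left] at (0,0) {$a_1$};\node[right] at (5.6,0) {$a_6$};
\node at (2.8,.8) {$F_+$};\node at (2.8,-.8) {$F_-$};
\end{tikzpicture}
\end{center}
Its roof has one diagonal and two Gorenstein facets $F_\pm$, with $R_{F_\pm}=[1,1,\mp3]$. Each is the hexagon which is the sum of three primitive segments and also of two unimodular triangles. Thus $\Mi(F_\pm)$ is the union of a plane and a line \cite[(2.5)]{Alt97}.
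\end{example}

%=====================================================================
\section{Deformations by regluing}\label{sec:reglue}

\subsection{Vector fields on toric charts}\label{ss:fields}
Let $A$ be a local Artinian $\CC$-algebra with maximal ideal $\fm_A$. If $V$ is a Cohen--Macaulay variety and $V'\subset V$ is open with complement of codimension at least three, then deformations of $V$ and of $V'$ over $A$ are equivalent. One passes from $V'$ to $V$ by pushing forward the structure sheaf; see \cite[Part I, \S9]{Art} or \cite[Appendix A]{IR}. Toric varieties are Cohen--Macaulay, so in particular $\Def_X=\Def_U$.

For $v\in N_\CC$ let $\partial_v$ be the derivation $\chi^u\mapsto\pair vu\chi^u$ of $\CC[M]$. The Lie algebra $L$ of all derivations of $\CC[M]$ is $M$-graded, and its part of degree $-R$ is $\{\chi^{-R}\partial_v\}\cong N_\CC$. For a face $F$ of the roof let $L_F\subset L$ consist of the vector fields which are regular on $X_F$. Then $L_F$ is the intersection of the $L_a$ over the vertices $a$ of $F$, and
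\begin{equation}\label{eq:La}
L_a(-R)=\begin{cases}N_\CC&\text{if }\pair aR\le0,\\ \CC\cdot a&\text{if }\pair aR=1,\\ 0&\text{if }\pair aR\ge2.\end{cases}
\end{equation}
The group $G_F(A)=\exp(L_F\otimes\fm_A)$ consists of the automorphisms of $A[X_F]=A\otimes\CC[X_F]$ which are the identity modulo $\fm_A$. All these groups are subgroups of $G(A)=\exp(L\otimes\fm_A)$, which acts on $A[M]$.

\subsection{The closing condition}\label{ss:closing}
For the rest of this section and in the next one, $n=3$. The variety $U$ is covered by the smooth charts $X_{e_i}$. Two consecutive ones meet in $X_{a_i}$, and all other intersections are the torus. Trivialize a deformation of $U$ on the torus and on each chart. Then it is given by subrings $g_i\,A[X_{e_i}]\subset A[M]$ with $g_i\in G(A)$ and $\gamma_i:=g_{i-1}^{-1}g_i\in G_{a_i}(A)$. Therefore $\Def_X(A)$ is the set of tuples
\begin{equation}\label{eq:closing}
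(\gamma_1,\dots,\gamma_m)\in\textstyle\prod_iG_{a_i}(A)\qquad\text{with}\qquad\gamma_1\gamma_2\cdots\gamma_m=1,
\end{equation}
modulo the substitutions $\gamma_i\mapsto h_{i-1}^{-1}\gamma_ih_i$ with $h_i\in G_{e_i}(A)$.

\subsection{The tangent space}
To first order, \eqref{eq:closing} says that $T^1_X$ is the space of \emph{cocycles} $(\xi_i)\in\bigoplus_iL_{a_i}$ with $\sum\xi_i=0$, modulo the \emph{coboundaries} $(h_i-h_{i-1})$ with $h_i\in L_{e_i}$. The next lemma is a special case of Altmann's formula \cite[\S2]{Alt00}. We need it in these coordinates.

\begin{definition}\label{def:P}
Let $\cP$ be the set of pairs $(i,R)$ with $R\in M\setminus\inte\sigma^\vee$ such that
\[
\pair{a_i}R=1,\qquad\pair{a_{i-1}}R\ge1,\qquad\pair{a_{i+1}}R\ge1.
\]
\end{definition}

\begin{lemma}\label{lem:T1}
\begin{enumerate}
\item If $R\in M\cap\inte\sigma^\vee$, then $T^1_X(-R)$ is the space of linear relations among the $a_i$ with $\pair{a_i}R=1$. It vanishes unless $R=R_F$ for a Gorenstein facet $F$.
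\item If $R\in M\setminus\inte\sigma^\vee$, then $(\xi_i)\mapsto(\xi_i)_{(i,R)\in\cP}$ is an isomorphism $T^1_X(-R)\to\bigoplus_{(i,R)\in\cP}\CC a_i$.
\end{enumerate}
In particular, $\cP$ is finite.
\end{lemma}
\begin{proof}
We work in degree $-R$ and use \eqref{eq:La}. Note that $L_{e_i}(-R)=0$ if $R\ge1$ on both ends of $e_i$.

In (i) there are thus no coboundaries, and the cocycles are the relations in question. The $a_i$ involved are the vertices of a face of the roof, so they are independent unless this face is a facet.

In (ii) the $a_i$ with $\pair{a_i}R\ge1$ are consecutive by convexity, say $a_1,\dots,a_p$ with $0\le p<m$. We have to show that $(\xi_i)\mapsto(\xi_i)_{1<i<p}$ identifies $T^1_X(-R)$ with $\bigoplus_{1<i<p}L_{a_i}(-R)$. This map kills coboundaries. It is onto, because $\xi_m\in N_\CC$ is arbitrary. If a cocycle lies in its kernel, put $h_i=\xi_2+\dots+\xi_i$ for $1\le i\le m$. Then $h_i=0$ for $i<p$, $h_p\in L_{a_p}$ if $p\ge1$, and $h_m=-\xi_1\in L_{a_1}$. Hence $h_i\in L_{e_i}$ for all $i$, and the cocycle is a coboundary.

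Finally, $T^1_X$ is finite dimensional because the singularity is isolated.
\end{proof}

%=====================================================================
\section{The versal deformation in dimension three}\label{sec:versal}

\subsection{The statement}
Define
\[
S=\Af^{\cP}\times\prod_{F\text{ Gorenstein}}\Mi(F).
\]
We denote the coordinates of the first factor by $x_{i,R}$ and those of the others by $t$.

\begin{theorem}\label{th:versal}
Let $X$ be an isolated toric singularity of dimension three. The completion of $S$ at the origin is the base of the miniversal deformation of $X$, and the family is given by the tuple \eqref{eq:gamma} below. In particular, the reduced components of the base are smooth. They correspond to the choices of one maximal edge decomposition for each Gorenstein facet of the roof.
\end{theorem}

The proof takes up the next three subsections. In the first two of them, $x$ and $t$ have values in $\fm_A$ and $t_p=0$, but we do not yet impose the equations $q_k(t)=0$.

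\subsection{A single facet}\label{ss:facet}
Let $F$ be a Gorenstein facet. We order its vertices $b_1,\dots,b_p$ according to the cyclic order of the $a_i$, and we put $z=\chi^{R_F}$ and $t_0=t_p=0$. By \eqref{eq:La} we can define
\[
\theta_{F,b_l}=\exp\big((t_l-t_{l-1})\,z^{-1}\partial_{b_l}\big)\in G_{b_l}(A),\qquad\text{that is,}\qquad
\theta_{F,b_l}(\chi^u)=\chi^u\Big(1+\frac{t_l-t_{l-1}}z\Big)^{\pair{b_l}u}.
\]
To the edge $e=[b_l,b_{l+1}]$ we attach $g_{F,e}=\theta_{F,b_1}\cdots\theta_{F,b_l}$. Induction on $l$ gives $g_{F,e}(z)=z+t_l$ and
\begin{equation}\label{eq:gl}
g_{F,e}(\chi^u)=\chi^u\,(1+t_l/z)^{\pair{b_l}u}\prod_{j<l}(1+t_j/z)^{-\pair{d_j}u}.
\end{equation}
For $l=p$ we obtain the full product $g_F=\theta_{F,b_1}\cdots\theta_{F,b_p}$, and taking logarithms yields
\begin{equation}\label{eq:hol}
g_F(\chi^u)=\chi^u\cdot\exp\Big(\sum_{k\ge1}\frac{(-1)^k}{k}\,z^{-k}\pair{q_k(t)}u\Big).
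\end{equation}
Thus $g_F=1$ if and only if $t$ is an $A$-valued point of $\Mi(F)$. For a facet which is not Gorenstein we put $\theta_{F,b}=g_{F,e}=g_F=1$.

\subsection{Gluing along the diagonals}
For every $(i,R)\in\cP$ we use Lemma~\ref{lem:descend} to choose an edge $[a_i,a_j]$ of the roof with $\pair{a_j}R\le0$, and we write $j=j(i,R)$. By Definition~\ref{def:P} this edge is a diagonal. By \eqref{eq:La} the vector field $\chi^{-R}\partial_{a_i}$ lies in $L_{[a_i,a_j]}$. So for each diagonal $[a_i,a_j]$ we can define
\[
v_{ij}=\sum_{R\,:\ j(i,R)=j}x_{i,R}\,\chi^{-R}\partial_{a_i},\qquad
\varepsilon_{ij}=\exp(v_{ij}-v_{ji})\in G_{[a_i,a_j]}(A).
\]
Note that $\varepsilon_{ji}=\varepsilon_{ij}^{-1}$. Now turn around the vertex $a_i$, starting at $e_{i-1}$ and ending at $e_i$. We meet facets $F^1,\dots,F^s$, separated by diagonals $[a_i,a_{j_1}],\dots,[a_i,a_{j_{s-1}}]$. Put
\begin{equation}\label{eq:gamma}
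\gamma_i=\theta_{F^1,a_i}\;\varepsilon_{ij_1}\;\theta_{F^2,a_i}\;\varepsilon_{ij_2}\cdots\varepsilon_{ij_{s-1}}\;\theta_{F^s,a_i}\in G_{a_i}(A).
\end{equation}

\begin{lemma}\label{lem:product}
If all $g_F$ are central in $G(A)$, then $\gamma_1\cdots\gamma_m=\prod_Fg_F$.
\end{lemma}
\begin{proof}
Regard $\gamma_1\cdots\gamma_m$ as a cyclic word in the $\theta$'s and $\varepsilon$'s. Rotating a word only conjugates its value, so it does not change a central value. If there is only one facet, then the word is $g_F$. Otherwise let $F$ be a leaf of the tree of facets, with vertices $a_i,a_{i+1},\dots,a_j$ and diagonal $[a_i,a_j]$. The word contains the string
\[
\varepsilon_{ij}\;\theta_{F,a_i}\theta_{F,a_{i+1}}\cdots\theta_{F,a_j}\;\varepsilon_{ji}.
\]
Its value is a conjugate of $g_F$, hence it is $g_F$. Deleting the string leaves the word of the subdivided polygon from which $F$ has been removed. We conclude by induction on the number of facets.
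\end{proof}

Let $h_S(A)$ be the set of $A$-valued points of $S$ supported at the origin. By \eqref{eq:hol} and Lemma~\ref{lem:product}, the tuple \eqref{eq:gamma} defines a morphism of functors $h_S\to\Def_X$.

\subsection{Versality}
We have to show that this morphism is bijective on tangent spaces and smooth.

\smallskip\noindent\emph{Step 1: the tangent map.}
The tangent space of $S$ is cut out by the equations $t_p=0$ and $q_1(t)=0$, for each Gorenstein facet. The parameter $x_{i,R}$ gives the cocycle of degree $-R$ with entries $a_i$ at the place $i$ and $-a_i$ at the place $j(i,R)$. Since $R\le0$ at the second place, Lemma~\ref{lem:T1}\,(ii) shows that these classes form a basis of the part of $T^1_X$ with $R\notin\inte\sigma^\vee$.

The parameters $t$ of a facet $F$ give the cocycle of degree $-R_F$ with entries $(t_l-t_{l-1})b_l$. The coefficients of any relation among the $b_l$ add up to zero, so they have the form $t_l-t_{l-1}$ for a unique $t$ with $t_p=0$. Moreover, $\sum_l(t_l-t_{l-1})b_l=-q_1(t)$. By Lemma~\ref{lem:T1}\,(i), the tangent map is bijective.

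\smallskip\noindent\emph{Step 2: smoothness.}
Let $A'\to A$ be a surjection whose kernel $J$ satisfies $\fm_{A'}J=0$. Let $(x,t)\in h_S(A)$, and suppose that we are given a lifting to $A'$ of the associated deformation. Since the maps $G_{e_i}(A')\to G_{e_i}(A)$ are onto, this lifting is represented by a tuple $(\widetilde\gamma_i)$ which reduces to \eqref{eq:gamma}.

Lift $(x,t)$ to $(x',t')$ so that the linear equations $t'_p=0$ and $q_1(t')=0$ still hold, and let $\gamma_i'$ be the resulting elements \eqref{eq:gamma}. The $q_k(t')$ have coefficients in $J$, and the subgroup $1+L\otimes J$ of $G(A')$ is central. Hence \eqref{eq:hol} and Lemma~\ref{lem:product} give
\[
\gamma_1'\cdots\gamma_m'=1+\omega,\qquad
\omega=\sum_F\sum_{k\ge2}\frac{(-1)^k}k\,\chi^{-kR_F}\,\partial_{q_{F,k}(t')},
\]
where $q_{F,k}$ denotes the polynomial $q_k$ of the Gorenstein facet $F$. Write $\widetilde\gamma_i=\gamma_i'\,(1+\xi_i)$ with $\xi_i\in L_{a_i}\otimes J$. The closing condition for $(\widetilde\gamma_i)$ reads $\omega+\sum_i\xi_i=0$.

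For $k\ge2$ we have $\pair{a_i}{kR_F}\ge2$ for all $i$. So by \eqref{eq:La} no $\xi_i$ has a component of degree $-kR_F$. These degrees are pairwise distinct, since $kR_F$ has minimum $k$ on $\Pi$ and attains it exactly on $F$. It follows that all $q_{F,k}(t')$ vanish. Thus $(x',t')\in h_S(A')$, and $(\xi_i)$ is a cocycle.

By Step 1 we can change $(x',t')$ by a $J$-valued tangent vector of $S$ so that $(\xi_i)$ becomes a coboundary. Then $(x',t')$ induces the given lifting. This proves Theorem~\ref{th:versal}.\qed

\begin{example}\label{ex:main2}
We continue Example~\ref{ex:main}. By Lemma~\ref{lem:descend}, only $i=1$ and $i=6$ occur in $\cP$. For $i=1$ we need $R=[1,\alpha,\beta]$ with $\alpha\le0$ and $|\beta|\le2+\alpha$, which has nine solutions. By symmetry, $S=\Af^{18}\times\Mi(F_+)\times\Mi(F_-)$. So the versal base has four components, of dimensions $20$, $21$, $21$ and $22$.
\end{example}

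\subsection{Lifting the family to the canonical model}
\begin{proposition}\label{prop:lift3}
The miniversal deformation of $X$ is the ring of global functions of a formal deformation of $X^+$. On the chart $X_F$, the latter is the deformation given by the tuple $(\theta_{F,b})_{b\in F}$. Over the subspace $t=0$ it is locally trivial, and there its Kodaira--Spencer map is onto $H^1(X^+,\Theta_{X^+})$.
\end{proposition}
\begin{proof}
Let $(x,t)\in h_S(A)$. The facets form a tree. So we can fix $h_F=1$ for one facet, and then there are unique $h_F\in G(A)$ with
\[
h_{F'}\,g_{F',e}=h_F\,g_{F,e}\,\varepsilon_{ij}
\]
whenever $F\cap F'=e=[a_i,a_j]$ and $F$ precedes $F'$ at $a_i$. The ring $h_Fg_{F,e}\,A[X_e]$ depends only on the edge $e$. At each vertex $a$ these rings are glued by elements of $G_a(A)$. So they define a deformation of the complement of the fixed points in $X^+$. Its restriction to $U$ is given by \eqref{eq:gamma}. By Subsection~\ref{ss:fields} it extends to $X^+$, and its global functions are those of its restriction to $U$. The description of the charts is clear from the construction.

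For the last claim, note that $H^1(X^+,\Theta)\to H^1(U,\Theta)=T^1_X$ is injective, because $\Theta_{X^+}$ is reflexive and $E$ has codimension at least two. If $R\in\inte\sigma^\vee$, then $L_e(-R)=0$ for all edges $e$. A \v Cech cocycle of degree $-R$ for the cover by the $X_F$ thus vanishes on adjacent facets, hence everywhere. In all other degrees the classes of the $x_{i,R}$ span even $T^1_X$.
\end{proof}

\subsection{Which bases occur}
\begin{corollary}\label{cor:occur}
Up to smooth factors, the versal bases of isolated toric threefold singularities are exactly the germs of finite products of Minkowski schemes of lattice polygons.
\end{corollary}
\begin{proof}
We first glue cones, allowing singular faces for the moment. Let $\sigma_1,\sigma_2$ have a common facet $\tau=\cone(a,b)$ and lie on opposite sides of it. Let $u\in M$ vanish on $\tau$ and be positive on $\sigma_2\setminus\tau$. The shear $\phi(v)=v+\lambda\pair vu(a+b)$ with $\lambda\in\ZZ$ is a lattice automorphism fixing $\tau$.

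Let $w$ be the inner normal of a facet of $\sigma_1$ other than $\tau$, or one of the forms $R_F$ of $\sigma_1$. Then $\pair{a+b}w>0$. So for $\lambda\gg0$ we have $w>1$ on the generators of $\phi(\sigma_2)$ outside $\tau$. The same holds with the two cones interchanged. Hence $\sigma_1\cup\phi(\sigma_2)$ is a pointed convex cone. Its facets are those of the two cones other than $\tau$, and its roof is the union of the two roofs.

Now start with the cones over finitely many given polygons in height one. Along each edge of lattice length $\ell>1$, glue on the cone over $\conv((0,0),(\ell,0),(0,1))$. This produces cones with smooth facets, which we glue to each other along such facets. The added triangles do not contribute to $S$, so Theorem~\ref{th:versal} gives the claim.
\end{proof}

\begin{remark}
Since all reduced components are smooth, Murphy's law \cite{Vak} fails for isolated toric threefold singularities. The $\QQ$-Gorenstein case of this statement is due to Petracci \cite{Pet}.
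\end{remark}

%=====================================================================
\section{The general fiber}\label{sec:general}

\subsection{Algebraization}
Here $n\ge3$ is arbitrary again. Let $(\Lambda,\fm)$ be a complete Noetherian local $\CC$-algebra with residue field $\CC$. Assume that it is a domain, with fraction field $\KK$. A formal deformation of $X$ over $\Lambda$ is given by an $\fm$-adically complete flat $\Lambda$-algebra $B$. Put $\cX=\Spec B$. The deformation is a \emph{smoothing} if the generic fiber $\cX_\KK$ is regular. This agrees with the usual notion for algebraic or analytic families, because the critical locus is finite over the base and commutes with completion. If $X$ is smoothable, then some formal arc in the versal base is a smoothing.

Let $Y\to X$ be a projective toric birational morphism which is an isomorphism over $U$, and let $E$ now denote its fiber over $0$.

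\begin{lemma}\label{lem:alg}
Let $\Lambda$ be a power series ring, $\fY$ a formal deformation of $Y$ over $\Lambda$, and $B=\Gamma(\fY,\cO)$. Then $B$ is a formal deformation of $X$, and the following holds.
\begin{enumerate}
\item $\fY$ is the completion of a projective morphism $f:\cY\to\cX$ with $Rf_*\cO_\cY=\cO_\cX$. Coherent sheaves and their cohomology are the same on $\cY$ and on $\fY$.
\item The fibers of $f$ have dimension at most $\dim E$. The locus $\cD\subset\cX$ of positive dimensional fibers is closed and finite over $\Lambda$, and $f$ is an isomorphism outside $\cD$.
\item $\cY_\KK$ is regular if and only if the rings $\widehat\cO_{\fY,y}\otimes_\Lambda\KK$ are regular for all closed points $y\in Y$.
\item If $\dim E\le n-2$ and $\cX_\KK$ is regular, then $\cY_\KK\to\cX_\KK$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $H^q(Y,\cO_Y)=0$ for $q>0$. So functions and an ample line bundle lift to $\fY$, and (i) follows from Grothendieck's theorems \cite[III, 4.1.5, 5.1.4, 5.4.5]{EGA}. By completeness, every point of $\cX$ or $\cY$ specializes into the special fiber, and a closed subscheme with finite special fiber is finite over $\Lambda$. Now (ii) follows from semicontinuity and $f_*\cO_\cY=\cO_\cX$.

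The ring $B$ is a quotient of a power series ring over a polynomial ring, so it is excellent \cite{Val}. Hence $\cO_{\cY,y}\to\widehat\cO_{\fY,y}$ is faithfully flat with regular fibers, which gives (iii).

The scheme $\cY$ is normal and connected, and its local rings at closed points have dimension $\dim\Lambda+n$. Under the assumptions of (iv), $f^{-1}(\cD)$ has dimension at most $\dim\Lambda+n-2$, so its codimension is at least two. Over a regular scheme, the exceptional locus of a proper birational morphism has pure codimension one \cite[IV, 21.12.12]{EGA}. Thus it misses $\cY_\KK$.
\end{proof}

\subsection{Getting rid of the exceptional curves}
A rational curve $C$ in a smooth $n$-fold moves in a family of expected dimension $n-3-K\cdot C$. If this number is negative, then $C$ should disappear under a general deformation. We need the following version of this principle.

\begin{proposition}\label{prop:curves}
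Let $Y=X^+$ and $\dim E\le1$. Assume that
\begin{enumerate}
\item there is a projective crepant toric resolution $\rho:Z\to Y$ which is an isomorphism outside the fixed points and satisfies $\rho_*\Theta_Z=\Theta_Y$, and
\item $K_Y\cdot C\ge n-2$ for all curves $C\subset E$.
\end{enumerate}
Let $\fY$ be a locally trivial deformation over $\Lambda=\CC[[x_1,\dots,x_s]]$ whose Kodaira--Spencer map is onto $H^1(Y,\Theta_Y)$. Then $\cY_\KK\to\cX_\KK$ is an isomorphism.
\end{proposition}
\begin{proof}
\emph{Step 1: the Kodaira--Spencer classes.}
Let $\Theta_\cY$ be the coherent sheaf which algebraizes the relative tangent sheaf of $\fY$. By local triviality it restricts to $\Theta_Y$. By Lemma~\ref{lem:alg}\,(ii), the functor $H^1$ is right exact on coherent sheaves on $\cY$, and $H^1(\cY,\Theta_\cY)$ is a finite $\Lambda$-module. Its reduction modulo $\fm$ is $H^1(Y,\Theta_Y)$.

Trivialize $\fY$ over the charts $X_F$. A derivation $\delta$ of $\Lambda$ then lifts to a derivation $\delta_F$ of each chart, and the differences $\delta_F-\delta_{F'}$ define a class $\kappa(\delta)\in H^1(\cY,\Theta_\cY)$. By Nakayama's lemma the classes $\kappa(\partial/\partial x_i)$ generate this module.

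Since $\rho$ is an isomorphism over the overlaps of the charts, the gluing maps of $\fY$ also define a deformation $\fZ$ of $Z$. It algebraizes to a regular scheme $\cZ$ with a morphism $\rho:\cZ\to\cY$, and $\rho_*\Theta_\cZ=\Theta_\cY$. As in Lemma~\ref{lem:alg}\,(ii), this morphism is an isomorphism outside a subset of $\cY$ which is finite over $\Lambda$.

\smallskip\noindent\emph{Step 2: an exceptional curve.}
Suppose that $\cY_\KK\to\cX_\KK$ contracts a curve. After a finite extension of $\KK$ it contracts a geometrically integral curve $C$. We replace $\Lambda$ by its normalization in this extension and pull back all families. Non-zero multiples of the $\partial/\partial x_i$ extend to derivations of the new $\Lambda$. So the classes $\kappa(\delta)$ still span $H^1(\cY_\KK,\Theta_\cY)$, and $\cZ_\KK$ is still regular.

We have $H^1(C,\cO_C)=0$, since it is a quotient of $H^1(\cY_\KK,\cO)=0$. Thus $C$ is smooth of genus zero, and its strict transform in $\cZ_\KK$ maps isomorphically to it. Let $\cC\subset\cZ$ be the closure of this strict transform, $\cI$ its ideal, and $\cN=\mathcal Hom(\cI/\cI^2,\cO_\cC)$. Applying derivations to $\cI$ on the formal scheme gives a map $\Theta_\cZ\to\cN$. On the generic fiber it yields the normal bundle sequence
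\[
0\to\Theta_C\to\Theta_\cZ|_C\to\cN|_C\to0.
\]
The curve $C$ specializes to an effective cycle $C_0$ on $Z$. The cycle $\rho_*C_0$ is supported in $E$, and it is non-zero because an ample line bundle on $\cY$ has positive degree on $C$. Therefore
\[
-\deg\Theta_\cZ|_C=K_Z\cdot C_0=K_Y\cdot\rho_*C_0\ge n-2.
\]
It follows that $\chi(\cN|_C)=\deg\Theta_\cZ|_C+n-3<0$, and so $H^1(C,\cN|_C)\ne0$.

\smallskip\noindent\emph{Step 3: the contradiction.}
On $\cY_\KK$, the cokernel of $\Theta_\cY=\rho_*\Theta_\cZ\to\rho_*\cN$ has finite support. By right exactness, $H^1(\cY_\KK,\Theta_\cY)\to H^1(C,\cN|_C)$ is onto. On the other hand, each $\delta_F$ is also a derivation of $\fZ$ over $X_F$. Applied to $\cI$, it defines a section of $\rho_*\cN$ over that chart. So the image of the cocycle $(\delta_F-\delta_{F'})$ is a coboundary, and every $\kappa(\delta)$ maps to zero. Since these classes span, this contradicts Step 2.
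\end{proof}

%=====================================================================
\section{Smoothing components in dimension three}\label{sec:smooth3}

\subsection{The family of an edge decomposition}
Let $n=3$, and fix an edge decomposition of a Gorenstein facet $F$, with $p\in I_0$. The associated linear subspace of $\Mi(F)$ is given by $t_l=s_\nu$ for $l\in I_\nu$, with coordinates $s_1,\dots,s_r$ and $s_0=0$. Put $z_\nu=z+s_\nu$. For $c\in M\cap b_1^\perp$ let $\eta_\nu(c)=-\min\pair{F_\nu}c$, and define
\[
B_F=\bigoplus_{c\in M\cap b_1^\perp}\chi^c\,z_0^{\eta_0(c)}\cdots z_r^{\eta_r(c)}\cdot\CC[z_0,\dots,z_r].
\]
This is the semigroup algebra of the Cayley cone, which is generated by the polytopes $F_\nu\times\{\mathbf e_\nu\}$ in $(N\cap R_F^\perp)_\RR\oplus\RR^{r+1}$. It is the total space used in \cite{Alt95,Alt97}. We have written it as a free extension in the sense of \cite{ACF1}: the lifted boundary elements $[c,\eta_0(c),\dots,\eta_r(c)]$ form a basis over $\CC[z_0,\dots,z_r]$. In particular, $B_F$ is flat over $\CC[s_1,\dots,s_r]$. Its fiber at $s=0$ is $\CC[X_F]$, because $\sum_\nu\eta_\nu(c)=-\min\pair Fc$.

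\begin{lemma}\label{lem:cayley}
Over this linear subspace, the deformation of $X_F$ given by $(\theta_{F,b})$ is the one given by $B_F$. Its complete local rings all have regular generic fibers if and only if all $F_\nu$ are unimodular.
\end{lemma}
\begin{proof}
Over an Artinian ring $A$, the functions on the first deformation are the intersection of the rings $g_{F,e}\,A[X_{b_l}]$, where $e=[b_l,b_{l+1}]$. Formula \eqref{eq:gl} gives
\[
g_{F,e}\big(\chi^cz^{-\pair{b_l}c}\big)=\chi^c\prod_\nu z_\nu^{-\pair{b_l^\nu}c},
\qquad\text{hence}\qquad
g_{F,e}\,A[X_{b_l}]=\bigoplus_c\chi^c\prod_\nu z_\nu^{-\pair{b_l^\nu}c}\cdot A[z].
\]
Since $\eta_\nu(c)\ge-\pair{b_l^\nu}c$, all these rings contain $B_F\otimes_{\CC[s]}A$. So we have an inclusion between two deformations of $X_F$, which must be an equality.

The open subset of $\Spec B_F$ where $z_\mu\ne0$ for all $\mu\ne\nu$ is the chart of the face $\cone(F_\nu\times\{\mathbf e_\nu\})$. It is smooth exactly if $F_\nu$ is unimodular. These charts cover the locus where the $s_\nu$ are pairwise distinct. This proves the ``if'' part.

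Conversely, if $F_\nu$ is not unimodular, then the orbit closure of its face lies in the singular locus. On this orbit closure $z_\nu$ vanishes, and the other $z_\mu$ are independent monomials. So $\CC[[s_1,\dots,s_r]]$ injects into its complete local ring at the fixed point, which is a domain. Thus the singular locus meets the generic fiber.
\end{proof}

\subsection{The criterion}
\begin{theorem}\label{th:smooth3}
Let $X$ be an isolated toric singularity of dimension three. A component of the versal base is a smoothing component if and only if all facets of the roof are Gorenstein and all summands in the associated edge decompositions are unimodular.

In particular, $X$ is smoothable if and only if every facet of the roof is Gorenstein, has primitive edges, and is a Minkowski sum of primitive segments and unimodular triangles.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the complete local ring of the reduced component. It is a power series ring. Let $\fY$ be the deformation of $Y=X^+$ over $\Lambda$ from Proposition~\ref{prop:lift3}. If a facet $F$ is not Gorenstein, then $X_F$ is singular and $\fY$ is trivial on it. For the other facets we have Lemma~\ref{lem:cayley}. So by Lemma~\ref{lem:alg}\,(iii), the condition of the theorem is equivalent to the regularity of $\cY_\KK$. By Lemma~\ref{lem:alg}\,(iv) it is necessary for a smoothing.

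Now assume that the condition holds. Then all edges of the roof are primitive. Successive star subdivisions at all lattice points of the roof give a projective crepant resolution $\rho:Z\to Y$, which is an isomorphism outside the fixed points. Let $\chi^{-R}\partial_v$ be a non-zero element of $L_F$. By \eqref{eq:La}, we have $R\le1$ on the vertices of $F$, with equality for at most one of them. Hence $R\le0$ on all other lattice points of $F$, and the vector field is regular on $\rho^{-1}(X_F)$. This shows that $\rho_*\Theta_Z=\Theta_Y$. Moreover $K_Y$ is an ample Cartier divisor, so $K_Y\cdot C\ge1$ for all curves $C\subset E$.

Therefore Proposition~\ref{prop:curves} applies to the restriction of $\fY$ to the subspace $t=0$. It says that the image of $\cD$ in $\Spec\Lambda$ misses the generic point of this subspace. As the image is closed, it also misses the generic point of $\Spec\Lambda$. Hence $\cX_\KK\cong\cY_\KK$ is regular.
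\end{proof}

\begin{example}
All four components in Example~\ref{ex:main2} are smoothing components. Every smoothing has to move both singular points of $X^+$, so it involves both degrees $-R_{F_+}$ and $-R_{F_-}$. Thus this singularity is smoothable, although no deformation in a single degree smooths it.
\end{example}

%=====================================================================
\section{Dimension at least four}\label{sec:higher}

\subsection{Lifting to a simplicial model}
Let $n\ge4$. Choose a triangulation of the roof without new vertices such that the associated morphism $Y\to X$ is projective, for instance by star subdivisions at the $a_i$. Then $Y$ is simplicial, $K_Y$ is nef, and the fiber $E$ over $0$ has dimension at most $n-2$.

\begin{proposition}\label{prop:lift4}
The functor of locally trivial deformations of $Y$ maps smoothly to $\Def_X$, and bijectively on tangent spaces. So both have the same versal base.
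\end{proposition}
\begin{proof}
Let $D_1,\dots,D_m$ be the invariant prime divisors of $Y$. For a nef $\QQ$-divisor $D$ one has $H^q(Y,\cO(\lfloor D\rfloor))=0$ for $q>0$ \cite[Theorem 9.3.5]{CLS}. This applies to $K_Y=-\sum D_j$. Since $a_i$ spans an extremal ray of $\sigma$, there is a $u\in M$ with $\pair{a_i}u<0$ and $\pair{a_j}u\ge0$ for $j\ne i$. For small rational $\epsilon>0$ we get
\[
K_Y-D_i=\lfloor K_Y+\epsilon\operatorname{div}(\chi^u)\rfloor.
\]
So $\cO(K_Y-D_i)$ has no higher cohomology either.

On the simplicial variety $Y$, all sheaves $\cO(D)$ with $D$ an integral divisor are Cohen--Macaulay. By Grothendieck duality for $Y\to X$ and local duality at $0$, the group $H^q_E(Y,\cO(D))$ is therefore Matlis dual to the stalk at $0$ of $H^{n-q}(Y,\cO(K_Y-D))$. Hence $H^q_E(Y,\cO)$ and $H^q_E(Y,\cO(D_i))$ vanish for $q<n$. The Euler sequence \cite[Theorem 8.1.6]{CLS}
\[
0\to\cO_Y^{\oplus(m-n)}\to\textstyle\bigoplus_i\cO(D_i)\to\Theta_Y\to0
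\]
now gives $H^q_E(Y,\Theta_Y)=0$ for $q\le n-2$, in particular for $q\le2$. Thus the restriction $H^q(Y,\Theta_Y)\to H^q(U,\Theta_U)$ is bijective for $q=1$ and injective for $q=2$. These are the maps on tangent and obstruction spaces. The standard smoothness criterion and $\Def_U=\Def_X$ finish the proof.
\end{proof}

\subsection{The criterion}
A \emph{wall} is an inner face of codimension one in the roof or in its triangulation. Suppose that $Y$ is smooth. For a wall with vertex set $W$, the two opposite vertices $b,b'$ satisfy a relation
\begin{equation}\label{eq:wall}
b+b'=\sum_{a\in W}\alpha_a\,a,\qquad\alpha_a\in\ZZ.
\end{equation}
The associated curve $C\cong\PP^1$ has normal bundle $\bigoplus_a\cO(-\alpha_a)$, and $K_Y\cdot C=\sum_a\alpha_a-2$.

\begin{theorem}\label{th:smooth4}
An isolated toric singularity of dimension $n\ge4$ is smoothable if and only if the following three conditions hold.
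\begin{enumerate}
\item The vertices of every facet of the roof form a basis of $N$.
\item Every inner face of the roof is a facet or a wall.
\item There is no wall for which all $\alpha_a$ in \eqref{eq:wall} are equal to $1$.
\end{enumerate}
In this case the versal base is smooth of dimension $h^1(X^+,\Theta_{X^+})$.
\end{theorem}

Condition (i) says that $X^+$ is smooth, and (ii) says that $\dim E\le1$. We prepare the proof with two lemmas.

\begin{lemma}\label{lem:positive}
If $Y$ is smooth and $\dim E\le1$, then $\alpha_a\ge1$ in all relations \eqref{eq:wall}. Consequently $Y=X^+$.
\end{lemma}
\begin{proof}
The simplex spanned by $W\setminus\{a\}$ is not inner, so it generates a face of $\sigma$. A linear form cutting out this face is positive on $a$, $b$ and $b'$. Hence $\alpha_a>0$. Now $K_Y\cdot C\ge n-3>0$ for all invariant curves $C\subset E$, so $K_Y$ is ample.
\end{proof}

The second lemma rests on an edge count known from the lower bound theorem for polytopes. The last map in the complex \eqref{eq:ishida} below is a version of the rigidity matrix used for it in \cite{Kal}.

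\begin{lemma}\label{lem:omega}
Let $Y$ be smooth. Then $H^3(Y,\Omega^2_Y)=0$. If $\dim E\ge2$, then $h^2(Y,\Omega^2_Y)>h^1(Y,\Omega^2_Y)$.
\end{lemma}
\begin{proof}
The sheaf $\Omega^2_Y$ is resolved by Ishida's complex \cite[Theorem 3.6]{Oda}
\begin{equation}\label{eq:ishida}
\textstyle\bigwedge^2M\otimes\cO_Y\longrightarrow\bigoplus_i(M\cap a_i^\perp)\otimes\cO_{D_i}\longrightarrow\bigoplus_e\cO_{V(e)},
\end{equation}
where $e$ runs through the edges of the triangulation and $V(e)$ is the orbit closure. The fans of all these varieties have convex support, so the three terms have no higher cohomology. Hence the global sections of \eqref{eq:ishida} compute $H^q(Y,\Omega^2_Y)$, and $H^3=0$.

This complex of sections is the same in the degrees $u$ and $\ell u$ for all $\ell\ge1$. As $H^1$ and $H^2$ are finite dimensional, they are concentrated in degree $0$. There $H^0$ vanishes, because the $a_i$ span $N_\RR$. If $f_1$ is the number of edges, then we obtain
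\[
h^2(\Omega_Y^2)-h^1(\Omega_Y^2)=f_1-(n-1)m+\tbinom n2.
\]

Order the maximal simplices so that each of them, except the first, shares a wall with an earlier one. The first has $\binom n2$ edges. Each later one adds at most one vertex, and if it does so, then it adds $n-1$ edges. This accounts for $\binom n2+(m-n)(n-1)=(n-1)m-\binom n2$ edges.

If $\dim E\ge2$, then there is an inner simplex of codimension two. Its link is a cycle $w_1,\dots,w_k$ with $k\ge3$. We begin the ordering with the $k$ maximal simplices around it. The last of these adds the edge $[w_k,w_1]$ but no vertex. Hence $f_1>(n-1)m-\binom n2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:smooth4}]
Assume (i)--(iii), so that $Y=X^+$ is smooth and $\dim E\le1$. Then $H^2(Y,\Theta_Y)=0$. By Proposition~\ref{prop:lift4}, the versal base of $X$ is that of $Y$, which is smooth. Lemma~\ref{lem:positive} and (iii) give $K_Y\cdot C\ge n-2$ for all curves $C\subset E$. So Proposition~\ref{prop:curves} applies with $Z=Y$, and $\cX_\KK\cong\cY_\KK$ is regular.

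Conversely, let $X$ be smoothable. By Proposition~\ref{prop:lift4} there is a locally trivial deformation $\fY$ of $Y$ over $\Lambda=\CC[[t]]$ such that $\cX_\KK$ is regular. By Lemma~\ref{lem:alg}\,(iv) we have $\cY_\KK\cong\cX_\KK$.

\smallskip\noindent\emph{Step 1: $Y$ is smooth.}
The complete local rings of $\fY$ are $\widehat\cO_{Y,y}[[t]]$. By Lemma~\ref{lem:alg}\,(iii) they become regular after inverting $t$. This forces $\widehat\cO_{Y,y}$ to be regular.

\smallskip\noindent\emph{Step 2: $\dim E\le1$.}
The relative $2$-forms on $\fY$ give a vector bundle on $\cY$ which restricts to $\Omega^2_Y$. Let $H^q$ denote its cohomology. For $q>0$ it is supported on $\cD$, which lies over the closed point of $\Spec\Lambda$. So it has finite dimension over $\CC$. There are exact sequences
\[
0\to H^q/tH^q\to H^q(Y,\Omega^2_Y)\to\ker\big(t:H^{q+1}\to H^{q+1}\big)\to0.
\]
For $q=3$, Lemma~\ref{lem:omega} gives $H^3=0$. The sequences for $q=2$ and $q=1$ then yield
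\[
h^2(Y,\Omega_Y^2)=\dim H^2/tH^2=\dim\ker\big(t:H^2\to H^2\big)\le h^1(Y,\Omega_Y^2).
\]
By Lemma~\ref{lem:omega} again, $\dim E\le1$. Now Lemma~\ref{lem:positive} shows that $Y=X^+$, and we have proved (i) and (ii).

\smallskip\noindent\emph{Step 3: condition} (iii).
The normal bundle $\cO(-1)^{\oplus(n-1)}$ has no $H^1$. So a curve $C\subset E$ with this normal bundle would lift to all orders, and hence to a closed subscheme of $\cY$ which is flat and proper over $\Lambda$. Its generic fiber would be a complete curve in the affine scheme $\cY_\KK\cong\cX_\KK$, which is impossible.
\end{proof}

\begin{example}
Let $X$ be the cone over the rational normal scroll with degrees $\alpha_1,\dots,\alpha_{n-1}\ge1$. Then $X^+$ is the total space of $\bigoplus_i\cO_{\PP^1}(-\alpha_i)$, and the roof has exactly one wall. We recover the classical fact that $X$ is smoothable unless it is the Segre cone over $\PP^1\times\PP^{n-2}$. Theorem~\ref{th:smooth4} says that in dimension at least four, every smoothable isolated toric singularity arises by contracting a tree of curves with such normal bundles in a smooth toric variety.
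\end{example}

\begin{remark}
If $X$ is not smoothable, then its versal base may be singular also for $n\ge4$. The cone over a smooth projective toric threefold $V$, in a sufficiently ample embedding, has the same versal base as $V$ by \cite{Sch}, and \cite{IR} contains many obstructed examples of such $V$. For these singularities Proposition~\ref{prop:lift4} still holds, but we do not obtain a closed formula like that of Theorem~\ref{th:versal}.
\end{remark}

\end{document}
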